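\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
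\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Relative Kazhdan--Lusztig formula for unitary periods]{Relative Kazhdan--Lusztig formula for unitary periods of $p$-adic general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. We express the number of unitary periods of an arbitrary irreducible representation of $\GL_N(E)$ in terms of perverse sheaves on a Vogan variety and the fixed spaces of involutions. We deduce that every irreducible component of a twisted commuting variety gives a period. We also disprove, for every $N\geq 10$, the conjecture of Feigon, Lapid and Offen that all Galois invariant irreducible representations are distinguished by a unitary group. In a natural family indexed by permutations, only an exponentially small proportion are distinguished.
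\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of $p$-adic fields, with conjugation $a\mapsto\bar a$ and quadratic character $\eta$ of $F^\times$. Let $G=\GL_N(E)$, and let $X$ be the space of nondegenerate Hermitian matrices, with the action $x\cdot g={}^t\bar gxg$. The stabilizer of $x$ is the unitary group $U(x)$, the fixed group of the involution $g\mapsto x^{-1}\,{}^t\bar g^{-1}x$. For a smooth representation $\pi$ of $G$ put
\[
m(\pi)=\sum_{x\in X/G}\dim\Hom_{U(x)}(\pi,\C).
\]
The sum has two terms. We call $\pi$ \emph{distinguished} if $m(\pi)>0$.

The computation of $m(\pi)$ for irreducible $\pi$ reduces to a single Galois invariant cuspidal line (Remark \ref{Lines}). So we fix a unitary cuspidal representation $\rho$ of $\GL_d(E)$ isomorphic to its Galois conjugate, and write $\rho[\lambda]=\rho\otimes|\det|_E^\lambda$. For a segment $\Delta=[a,b]\subset\Z$, let $\St(\Delta)$ be the irreducible quotient of $\rho[a]\times\cdots\times\rho[b]$. We write $[a,b]\prec[a',b']$, and call the two segments linked, if $a<a'\leq b+1\leq b'$. For a multisegment $\m=\Delta_1+\cdots+\Delta_t$, ordered so that $\Delta_j\not\prec\Delta_l$ for $j<l$, let $L(\m)$ be the irreducible quotient of $\St(\Delta_1)\times\cdots\times\St(\Delta_t)$ \cite{Zel}. Every $L(\m)$ is Galois invariant.

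Let $\nu_i$ be the number of segments of $\m$ that contain $i$. Put $n=\sum\nu_i$, so that $N=nd$. Take a graded vector space $\VV=\bigoplus\VV_i$ with $\dim\VV_i=\nu_i$, and set
\[
V=\bigoplus_i\Hom(\VV_i,\VV_{i-1}),\qquad H=\prod_i\GL(\VV_i).
\]
Then $V$ is the Vogan variety of the cuspidal support $\nu$. Its $H$-orbits $O_\m$ correspond to the multisegments with this support, and we write $\IC(\m)$ for the simple perverse sheaf on $\overline{O_\m}$.

The $p$-adic Kazhdan--Lusztig theorem computes composition series of standard representations from the stalks of these sheaves \cite{CG}. For the unramified principal series, Chai \cite{Cha} extends it to the semidirect product of $\GL_N(\mathbb Q_p)$ with an outer involution. Such twisted theorems describe how an involution acts on a representation, which is what twisted endoscopy requires (compare \cite{CHL}). In this paper we use the same geometry for a different question about an involution: which representations have a linear form invariant under its fixed group?

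Jacquet related unitary periods to quadratic base change \cite{Jac}. A distinguished irreducible representation is Galois invariant. Feigon, Lapid and Offen conjectured the converse: every Galois invariant irreducible representation should be distinguished by the quasi-split unitary group \cite[Conjecture 6.12]{FLO}. They proved this for generic, unitarizable and ladder representations. Beuzart-Plessis \cite{BP} determined $m(\pi)$ for all generic $\pi$.

Let $s$ run over the $H$-conjugacy classes of elements of $H$ with $s^2=1$. Let $H^s$ be the centralizer of $s$, and let $\iota:V^s\to V$ be the inclusion of its fixed space. One may view $V^s$ as the Vogan variety of a cuspidal support of $\GL_N(F)$ whose base change is $\nu$. For an $H$-equivariant complex $\cA$ on $V$ put
\[
\cQ_s(\cA)=H^*_{H^s}(V^s,\iota^!\cA).
\]
Define $\cM_s(\m)$ as the cokernel of
\[
\bigoplus_{\n}\bigoplus_{k>0}\Ext^k_H(\IC(\n),\IC(\m))\otimes\cQ_s(\IC(\n))\longrightarrow\cQ_s(\IC(\m)).
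\]
The basic result is the following relative Kazhdan--Lusztig formula.

\begin{theorem}[Theorem \ref{Main1}]\label{I1}
For every multisegment $\m$,
\[
m(L(\m))=\sum_s\dim\cM_s(\m).
\]
\end{theorem}

In particular $m(L(\m))$ depends neither on $E/F$ nor on $\rho$. It is also invariant under the Zelevinsky involution, and for generic representations we recover the formula of Beuzart-Plessis (Corollary \ref{Cor}).

Identify $V^*$ with $\bigoplus_i\Hom(\VV_{i-1},\VV_i)$, and consider the commuting varieties
\[
\Lambda=\{(y,\xi)\in V\times V^*\mid y\xi=\xi y\},\qquad
\Lambda_s=\{(y,\xi)\in\Lambda\mid sys=y,\ s\xi s=-\xi\}.
\]
An irreducible component of $\Lambda_s$ \emph{lies over} $O_\m$ if $y\in O_\m$ at its generic point. We call $\m$ \emph{rigid} if the conormal bundle of $O_\m$ has a dense $H$-orbit. Generic and ladder representations are rigid \cite{LM2}, and so are those of Arthur type \cite{CFMMX}.

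\begin{theorem}[Theorem \ref{Main2}]\label{I2}
The number $m(L(\m))$ is at least the number of pairs $(s,C)$, where $C$ is an irreducible component of $\Lambda_s$ lying over $O_\m$. If $\m$ is rigid, then $L(\m)$ is distinguished.
\end{theorem}

Following \cite{LM1}, call $\m$ \emph{regular} if its segments have distinct beginnings and distinct ends. For such $\m$, let $\Gamma(\m)$ be the graph on the segments of $\m$ in which $[a,b]\prec[a',b']$ are joined unless $\m$ contains a segment $[c,e]$ with $a<c<a'$ and $b<e<b'$.

\begin{theorem}[Theorems \ref{Main3} and \ref{Main4}]\label{I3}
If $\m$ is regular, then $m(L(\m))$ is at most the number of proper $2$-colourings of $\Gamma(\m)$, with equality if $\m$ is rigid. In particular, for every $E/F$ and with $\rho$ the trivial character, the Galois invariant representation
\[
L([5,6]+[2,5]+[4,4]+[3,3]+[1,2])
\]
of $\GL_{10}(E)$ is not distinguished by any unitary group. The conjecture of Feigon, Lapid and Offen fails for all $N\geq10$.
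\end{theorem}

The failure is typical. Among the $k!$ representations attached to the multisegments $\sum_j[j,k+w(j)]$, $w\in S_k$, the proportion of distinguished ones tends to zero exponentially in $k$.

Theorem \ref{I1} is exact and can be evaluated by linear algebra with explicit polynomials. We do not obtain a closed combinatorial criterion for arbitrary $\m$. In particular, we do not know whether every distinguished representation comes from a component of some $\Lambda_s$.

Section 2 attaches to $X$ a module over a completed Hecke algebra and recalls the results on open periods that we need. Section 3 describes this module by explicit generators. Section 4 constructs the same module from sheaves on $V$. Section 5 proves Theorem \ref{I1}, and Section 6 proves Theorems \ref{I2} and \ref{I3}.

The main analytic input is the functional equation of \cite{FLO}, whose unramified case is due to Hironaka \cite{Hir}. The passage from Hecke algebras to sheaves follows \cite{BK,VV}, and the filtrations in Section 4 are modelled on those of Kato \cite{Kat}. That periods should be described by a geometric object on the space of parameters is the principle of \cite{BZSV}. Shtotland \cite{Sht} has given a realization of this kind, in $K$-theory, for the Iwahori fixed functions on $\GL_{2n}/\mathrm{Sp}_{2n}$.

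\section{Representations of $\GL_N(E)$}

\subsection{Hecke algebra}

Let $I\subset\Z^n$ be the set of words $\bi=(i_1,\dots,i_n)$ in which each $i$ occurs $\nu_i$ times. Let $P$ be the block upper triangular parabolic subgroup of type $(d,\dots,d)$, with Levi subgroup $M$. We view $S_n$ as a group of block permutation matrices and write $r_k=(k,k+1)$. Induction $i_P$ and Jacquet functors $\Jac$ are normalized.

Put $\cO=\C[[u_1,\dots,u_n]]$, with fraction field $\K$, and
\[
\tau_\bi=\rho[i_1+u_1]\otimes\cdots\otimes\rho[i_n+u_n],\qquad \Pi=\bigoplus_{\bi\in I}i_P\tau_\bi .
\]
The representation $\tau_\bi$ is a flat base change of the projective representation $\rho^{\otimes n}\otimes\C[M/M^1]$, where $M^1$ is generated by the compact subgroups of $M$. Let $\cH$ be the algebra of $G$-endomorphisms of $\Pi$ that are continuous for the $(u)$-adic topology. Let $1_\bi\in\cH$ be the projection on $i_P\tau_\bi$.

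By Bernstein's theory, $\pi\mapsto\Hom_G(\Pi,\pi)$ is an equivalence from representations of finite length with cuspidal support $\nu$ to finite dimensional right $\cH$-modules. Its inverse is $-\otimes_\cH\Pi$.

Let $\cN_k$ be the intertwining operator attached to $r_k$, normalized so as to preserve the Whittaker functional. These operators satisfy the Coxeter relations and permute the $u_l$ and the $1_\bi$. Writing $r_k$ for $\cN_k$, we obtain an embedding $\cH\subset\K^I\rtimes S_n$.

\begin{lemma}\label{Hecke}
The algebra $\cH$ is generated by $\cO$, the $1_\bi$, and the elements $\psi_k$ given by
\begin{equation}\label{psi}
\psi_k1_\bi=\begin{cases}
(u_k-u_{k+1})^{-1}(1-r_k)1_\bi& i_k=i_{k+1},\\
(u_k-u_{k+1})r_k1_\bi& i_k=i_{k+1}+1,\\
r_k1_\bi&\text{otherwise.}
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
By \cite{Hei}, $\cH$ is generated by $\cO$, the $1_\bi$, and the standard intertwining operators of the $r_k$, each corrected by an element of $\K1_\bi$ that removes its pole. The standard operator is regular if $i_k\neq i_{k+1}$. Otherwise it has a simple pole along $u_k=u_{k+1}$.

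By \cite{Sha}, $\cN_k$ is the standard operator times a unit times $\gamma(z,\rho\times\tilde\rho)$, where $z=i_k+u_k-i_{k+1}-u_{k+1}$. This factor has a simple zero at $z=0$, a simple pole at $z=1$, and no other real zero or pole. If $i_k=i_{k+1}$, then $\cN_k$ is the identity along $u_k=u_{k+1}$, since $\rho\times\rho$ is irreducible. So in every case $\psi_k1_\bi$ is regular, and it is a unit times the standard operator up to an element of $\K1_\bi$.
\end{proof}

\subsection{Geometric lemma}

Write $\cS(Y)$ for the locally constant compactly supported functions on $Y$. Define the right exact functor
\[
\cF(\pi)=(\cS(X)\otimes\pi)_G\simeq\bigoplus_{x\in X/G}\pi_{U(x)}.
\]
Our object of study is the left $\cH$-module $\cP=\cF(\Pi)$. For irreducible $\pi$ with cuspidal support $\nu$,
\begin{equation}\label{head}
m(\pi)=\dim\cF(\pi)=\dim\,\Hom_G(\Pi,\pi)\otimes_\cH\cP .
\end{equation}

We have $1_\bi\cP=(\Jac_P\,\cS(X)\otimes\tau_\bi)_M$. For a locally closed $P$-stable subset $Y\subset X$, define $\cP(Y)$ by replacing $X$ with $Y$ in this formula. By projectivity, a decomposition into an open and a closed subset gives a short exact sequence.

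Suppose that $Y$ is stable under a parabolic subgroup $Q\supset P$ with Levi subgroup $M_Q$. By induction in stages, $\cP(Y)$ is then a module over the subalgebra $\cH_Q$ generated by $\cO$, the $1_\bi$, and the $\psi_k$ with $r_k\in Q$.

We recall the geometric lemma for $X$; see \cite[\S6]{FLO} and \cite{Off}. Let $Y=X\cap{}^tQwQ$ be nonempty, where $w\in S_N$ has minimal length in its double coset. Then $w^2=1$. Put $M'=M_Q\cap wM_Qw^{-1}$. The contribution of $Y$ to $\cF(i_Q\tau)$ is, functorially in $\tau$,
\begin{equation}\label{GL}
\big(\cS(X\cap wM')\otimes\Jac_{\bar Q'}\,\tau\big)_{M'},
\end{equation}
where $\bar Q'$ is the block lower triangular parabolic subgroup of $M_Q$ with Levi subgroup $M'$. No modulus character occurs. The space $X\cap wM'$ is a product of spaces of Hermitian matrices, one for each block fixed by $w$, and of general linear groups, one for each pair of blocks exchanged by $w$. The stabilizer for such a pair consists of the elements $(g,{}^t\bar g^{-1})$.

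For an involution $\sigma\in S_n$, let $X_\sigma=X\cap{}^tP\sigma P$. Let $\mathfrak p_\sigma\subset\cO$ be the prime ideal generated by the $u_k-u_{\sigma(k)}$, and let $f(\sigma)$ be the number of fixed points of $\sigma$.

\begin{lemma}\label{Filt}
The $\cO$-module $1_\bi\cP$ has a finite filtration with quotients $1_\bi\cP(X_\sigma)$. This quotient is zero unless $\sigma$ fixes $\bi$. In that case it is free of rank $2^{f(\sigma)}$ over $\cO/\mathfrak p_\sigma$.
\end{lemma}

\begin{proof}
Apply \eqref{GL} with $Q=P$. Since $\rho$ is cuspidal, only cells with $M'=M$ contribute, and these are the $X_\sigma$. We have $m(\rho)=2$ by \cite{FLO}, and $|\det|$ is trivial on unitary groups. So a fixed point $k$ contributes a free module of rank $2$ in the variable $u_k$. The twist of $\rho[\lambda]$ by $g\mapsto{}^t\bar g^{-1}$ is the contragredient of $\rho[\lambda]$. So a pair $\{k,l\}$ contributes zero if $i_k\neq i_l$, and $\C[[u_k,u_l]]/(u_k-u_l)$ if $i_k=i_l$.
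\end{proof}

We write $\cP^\circ=\cP(X_1)\subset\cP$ for the contribution of the open cell.

\begin{remark}\label{Lines}
An arbitrary irreducible representation is a product $\pi=\pi_1\times\cdots\times\pi_r$ of irreducible representations on distinct cuspidal lines. Apply \eqref{GL} to a projective resolution of $\pi_1\otimes\cdots\otimes\pi_r$. A cell can contribute only if it matches every line with its Galois conjugate, and there is at most one such cell. Hence $m(\pi)=0$ unless $\pi$ is Galois invariant. In that case $m(\pi)$ is the product of the $m(\pi_j)$ over the Galois invariant lines. Twisting by $|\det|^\lambda$ does not change $m$, so the representations $L(\m)$ cover all cases.
\end{remark}

\subsection{Open periods}

The representation $\rho$ is the base change of exactly two cuspidal representations $\rho_+$ and $\rho_-=\rho_+\otimes\eta$ of $\GL_d(F)$ \cite{AC}. They give a basis $\alpha_+,\alpha_-$ of $\cF(\rho)^*$ \cite[\S\S12--13]{FLO}. For $\bc\in\{\pm\}^n$, the \emph{open period} $J_\bc(\lambda)$ is the meromorphic family of linear forms on $\cF(\rho[\lambda_1]\times\cdots\times\rho[\lambda_n])$ that is given by $\alpha_{c_1}\otimes\cdots\otimes\alpha_{c_n}$ on the open cell.

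\begin{theorem}[{\cite[Theorem 12.4]{FLO}}]\label{FE}
For suitable nonzero constants $a_\bc$, the forms
\[
\cJ_\bc(\lambda)=a_\bc\prod_{k<l}\gamma\big(\lambda_k-\lambda_l,\rho_{c_k}\times\tilde\rho_{c_l}\otimes\eta\big)\cdot J_\bc(\lambda)
\]
satisfy $\cJ_{r_k\bc}(r_k\lambda)\circ\cN_k=\cJ_\bc(\lambda)$ for all $k$.
\end{theorem}

If $c_k=c_l$, the $\gamma$-factor has no real zero or pole. If $c_k\neq c_l$, it has a simple zero at $0$, a simple pole at $1$, and no other real zero or pole.

\section{The Hecke module of Hermitian forms}

\subsection{Polynomial model}

Let
\[
\cD=\bigoplus_{\bi\in I,\ \bc\in\{\pm\}^n}\K\,1_{\bi,\bc}.
\]
The group $S_n$ acts by permuting simultaneously the variables, the letters of $\bi$, and the colours $c_k$. This makes $\cD$ a module over $\K^I\rtimes S_n$, and hence over $\cH$. Define
\begin{equation}\label{euler}
e_{\bi,\bc}=\prod_{\substack{k<l,\ c_k\neq c_l\\ i_l-i_k\in\{0,1\}}}(u_k-u_l)\cdot1_{\bi,\bc}.
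\end{equation}

\begin{lemma}\label{Phi}
There is an $\cH$-linear map $\Phi:\cP\to\cD$ that maps $\cP^\circ$ isomorphically onto $\bigoplus\cO e_{\bi,\bc}$. Its kernel is the $\cO$-torsion submodule of $\cP$.
\end{lemma}

\begin{proof}
Expand the forms $\cJ_\bc(\lambda)$ at $\lambda=\bi+u$. This gives an $\cO$-linear map $\cJ:\cP\to\cD$, which is $\cH$-linear by Theorem \ref{FE}. The $J_\bc$ identify $1_\bi\cP^\circ$ with $\cO^{2^n}$. So $\cJ$ maps $\cP^\circ$ isomorphically onto the $\cO$-span of the elements
\[
\prod_{\substack{k<l,\ c_k\neq c_l\\ i_k=i_l}}(u_k-u_l)\prod_{\substack{k<l,\ c_k\neq c_l\\ i_k=i_l+1}}(u_k-u_l)^{-1}\cdot1_{\bi,\bc}.
\]
Multiply the $(\bi,\bc)$-component by $\prod(u_k-u_l)$, taken over all ordered pairs $(k,l)$ with $c_k\neq c_l$ and $i_k=i_l+1$. This operation commutes with $S_n$, and it turns the displayed element into $\pm e_{\bi,\bc}$. Let $\Phi$ be the resulting map. The last assertion holds because $\cP/\cP^\circ$ is torsion, by Lemma \ref{Filt}.
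\end{proof}

\begin{lemma}\label{Rank1}
If $n\leq2$, then $\cP$ is free over $\cO$ and is generated over $\cH$ by $\cP^\circ$.
\end{lemma}

\begin{proof}
We have $\cP=\cP^\circ$ unless $n=2$ and $\bi=(i,i)$. In that case put $\delta=u_1-u_2$, so that $\cP/\cP^\circ\simeq\cO/\delta$. The module $\Phi(\cP^\circ)$ has basis $1_{++},\ 1_{--},\ \delta1_{+-},\ \delta1_{-+}$. The map $\Phi$ induces
\[
\cO/\delta\simeq\cP/\cP^\circ\longrightarrow\delta^{-1}\Phi(\cP^\circ)/\Phi(\cP^\circ),
\]
and the target is free over the discrete valuation ring $\cO/\delta$. The element $\psi_1(\delta1_{+-})=1_{+-}+1_{-+}$ is a primitive vector of the target, and it comes from $\psi_1\cP^\circ$. So the map is injective and $\psi_1\cP^\circ$ generates its source. Thus $\Phi$ identifies $\cP$ with the free module with basis $1_{++},\ 1_{--},\ \delta1_{+-},\ 1_{+-}+1_{-+}$.
\end{proof}

\subsection{Generation and torsion}

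\begin{proposition}\label{Gen}
The $\cH$-module $\cP$ is generated by $\cP^\circ$.
\end{proposition}

\begin{proof}
Order the cells ${}^tPwP$ by closure, with the open cell smallest. Let $X_{\leq\sigma}$ be the intersection of $X$ with the union of the cells $\leq\sigma$. It is open in $X$. We show by induction that $\cP(X_{\leq\sigma})\subset\cH\cP^\circ$ for every involution $\sigma\in S_n$.

Let $\sigma\neq1$, and choose $k$ with $\sigma(k)>\sigma(k+1)$. Let $Q$ be generated by $P$ and $r_k$, and put $Y=X\cap{}^tQ\sigma Q$. The cell of $\sigma$ is the closed cell in ${}^tQ\sigma Q$. Hence $X_{\leq\sigma}$ is $Q$-stable, and $Y$ is closed in it.

Only two cells contribute to $\cP(Y)$, namely $X_\sigma$ and a cell $X_{\sigma'}$ which is open in $Y$. Here $\sigma'=r_k\sigma$ if $\sigma(k)=k+1$, and $\sigma'=r_k\sigma r_k$ otherwise. By the induction hypothesis, it suffices to show that $\cP(X_{\sigma'})$ generates $\cP(Y)$ over $\cH_Q$. We apply \eqref{GL} with $w=\sigma'$ and $\tau=\bigoplus_\bi i_{P\cap M_Q}\tau_\bi$.

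If $\sigma(k)=k+1$, then $M'=M_Q$. So $\cP(Y)$ is the completed tensor product of the module $\cP$ for the blocks $k,k+1$ with a module for the remaining blocks. The claim follows from Lemma \ref{Rank1}.

If $\sigma(k)\neq k+1$, then $M'=M$. The submodule $\cP(X_{\sigma'})$ comes from the open Bruhat cell in $\Jac_{\bar P\cap M_Q}\,\tau$. That cell gives the unit of Bernstein's second adjunction, so it generates the Jacquet module over $\cH_Q$. The claim follows.
\end{proof}

\begin{proposition}\label{Tor}
The $\cO$-module $\cP$ is torsion free.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{Filt}, some $\mathfrak p_\sigma$ with $\sigma\neq1$ is an associated prime of some $1_\bi\cP$.

The element $\varphi_k=(u_k-u_{k+1})r_k$ lies in $\cH$, and $\varphi_k^2=-(u_k-u_{k+1})^2$. If $\sigma(k)\neq k+1$, then $u_k-u_{k+1}\notin\mathfrak p_\sigma$. So $\varphi_k$ gives an $r_k$-semilinear isomorphism from the localization of $1_\bi\cP$ at $\mathfrak p_\sigma$ to that of $1_{r_k\bi}\cP$ at $\mathfrak p_{r_k\sigma r_k}$. By a sequence of such moves, which never exchange $k$ with $\sigma(k)$, we may assume that $\sigma=r_1r_3\cdots r_{2j-1}$.

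Let $Q$ be generated by $P$ and $r_1,r_3,\dots,r_{2j-1}$. The module $\cP(X_{\sigma'})$ survives localization at $\mathfrak p_\sigma$ only if $\mathfrak p_{\sigma'}\subset\mathfrak p_\sigma$, and then $\sigma'\in Q$. So $\cP$ and $\cP(X\cap{}^tQQ)$ have the same localization at $\mathfrak p_\sigma$. By \eqref{GL}, the latter is a direct sum of completed tensor products of modules $\cP$ with $n\leq2$. It is free by Lemma \ref{Rank1}, which is a contradiction.
\end{proof}

Lemma \ref{Phi} and the two propositions give the following description.

\begin{theorem}\label{Model}
The map $\Phi$ is an isomorphism from $\cP$ onto $\sum_{\bi,\bc}\cH e_{\bi,\bc}\subset\cD$.
\end{theorem}

\section{Sheaves on the Vogan variety}

\subsection{Geometry of the Hecke algebra}

For $\bi\in I$, let $\cB_\bi$ be the variety of graded flags $0=W_0\subset\cdots\subset W_n=\VV$ in which $W_k/W_{k-1}$ is a line of degree $i_k$. Put
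\[
\cY_\bi=\{(y,W)\in V\times\cB_\bi\mid yW_k\subset W_{k-1}\text{ for all }k\}.
\]
Let $\cL_\bi$ be the direct image on $V$ of the constant sheaf of $\cY_\bi$. Put $\cL=\bigoplus\cL_\bi$ and $R=\Ext_H^*(\cL,\cL)$. We use the following known facts.

\begin{enumerate}
\item[(A)] Stabilizers in $H$ are connected. The complex $\cL$ is a sum of shifts of the $\IC(\m)$, and each of them occurs. The stalks and costalks of $\IC(\m)$ lie in degrees congruent to $\dim O_\m$ modulo $2$ \cite{Lus}.
\item[(B)] The algebra $R$ acts faithfully on $H_H^*(V,\cL)=\bigoplus\C[u_1,\dots,u_n]1_\bi$, where $u_k$ is the first Chern class of $W_k/W_{k-1}$. It is generated by the $u_k$, the $1_\bi$ and operators which, up to sign, are those of \eqref{psi} \cite{VV}.
\item[(C)] Write $\m=m_1\Delta_1+\cdots+m_r\Delta_r$ with $\Delta_j=[a_j,b_j]$ and $(b_j,a_j)$ strictly decreasing in lexicographic order. Consider graded partial flags whose successive quotients are, for $j=1,\dots,r$ in turn, $m_j$-dimensional spaces of degrees $a_j,a_j+1,\dots,b_j$. The variety $\widetilde O_\m$ of pairs $(y,W)$ with $W$ a $y$-stable flag of this type is a resolution of $\overline{O_\m}$, and it is an isomorphism over $O_\m$ \cite{Rei}.
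\end{enumerate}

By (B) and Lemma \ref{Hecke}, $\cH$ is the completion of $R$ with respect to its grading.

\subsection{Fixed spaces of involutions}

Fix $s\in H$ with $s^2=1$, with eigenspaces $\VV^\pm$, and write $K=H^s$. The $K$-orbits $\Sigma$ in $O_\m\cap V^s$ correspond to the decompositions $\m=\m_++\m_-$ in which $\m_\pm$ has the graded dimension of $\VV^\pm$. They are the connected components of the smooth variety $O_\m^s$. For $y\in\Sigma$, the stabilizers $H_y$ and $K_y$ are connected, with reductive quotients
\begin{equation}\label{stab}
\prod_j\GL(m_j)\qquad\text{and}\qquad\prod_j\GL(m_j^+)\times\GL(m_j^-).
\end{equation}
Here $m_j^\pm$ is the multiplicity of $\Delta_j$ in $\m_\pm$. Thus $H_H^*(O_\m)$ and $H^*_K(\Sigma)$ are polynomial rings on generators of even degree.

For a locally closed $H$-stable subset $Z\subset V$, let $\cQ_s(Z,\cA)$ be the $K$-equivariant cohomology of the $!$-restriction of $\cA$ to $Z\cap V^s$.

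\begin{lemma}\label{Par}
Let $\cA$ and $\cA'$ be finite sums of shifts of the $\IC(\n)$.
\begin{enumerate}
\item If $Z'$ is closed and $H$-stable in $Z$, then
\[
0\to\cQ_s(Z',\cA)\to\cQ_s(Z,\cA)\to\cQ_s(Z\smallsetminus Z',\cA)\to0
\]
is exact.
\item Restriction of $\Ext_H^*(\cA',\cA)$ to an $H$-stable open subset is surjective.
\item For an orbit $j:O\to V$ we have, up to shifts,
\[
\cQ_s(O,\cA)=\bigoplus_{\Sigma\subset O}H_K^*(\Sigma)\otimes_{H_H^*(O)}H_H^*(O,j^!\cA).
\]
The summand indexed by $\Sigma$ is free over $H^*_K(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\cA$ and $\cA'$ are simple. By (A) and the evenness of $H_H^*(O)$, each of $j^*\cA'$ and $j^!\cA$ is a sum of shifts of the constant sheaf, with all shifts of one parity. This gives (3). It also shows, by induction on the number of orbits, that the groups in (1), and likewise those in (2), lie in degrees of one parity. So the connecting maps vanish.
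\end{proof}

Let $\bc\in\{\pm\}^n$ be such that, for all $i$, exactly $\dim\VV_i^\pm$ indices $k$ have $(i_k,c_k)=(i,\pm)$. Every pair $(\bi,\bc)$ satisfies this for a unique class $s$. Let $\cB_{\bi,\bc}\subset\cB_\bi$ consist of the $s$-stable flags for which $s$ acts on $W_k/W_{k-1}$ by $c_k$. Let $\cY_{\bi,\bc}$ consist of the $(y,W)\in\cY_\bi$ with $y\in V^s$ and $W\in\cB_{\bi,\bc}$. It is a connected component of $\cY_\bi^s$.

The space $\cQ_s(\cL_\bi)$ is the equivariant Borel--Moore homology of the preimage of $V^s$ in $\cY_\bi$. So we have fundamental classes
\[
\kappa_{\bi,\bc}=[\cY_{\bi,\bc}]\in\cQ_s(\cL_\bi).
\]

\begin{proposition}\label{GeoGen}
Let $Z\subset V$ be closed and $H$-stable. Then $\cQ_s(Z,\cL)$ is generated over $R$ by the classes $\kappa_{\bi,\bc}$ for which $\cL_\bi$ is supported in $Z$.
\end{proposition}

\begin{proof}
We use induction on the number of orbits in $Z$. Let $O=O_\m$ be open in $Z$. By Lemma \ref{Par}(1), it suffices to show that these classes generate the quotient $\cQ_s(O,\cL)$.

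Fix $\Sigma\subset O$ and $y\in\Sigma$. The unique flag in $\widetilde O_\m$ above $y$ is $s$-stable. Its successive quotients are the multiplicity spaces of the $\Delta_j$, which split into parts of dimensions $m_j^+$ and $m_j^-$. Let $\bi$ be the word that refines the type of this flag. Let $\bc$ list, within each step, first the $m_j^+$ plus signs and then the $m_j^-$ minus signs. Then $\cL_\bi$ is supported on $\overline O$.

The variety $\cY_{\bi,\bc}$ is irreducible, so its image meets $O$ only in $\Sigma$. Over $\Sigma$, it is the bundle of complete flags in the plus and minus parts of all steps.

Let $\widetilde\cL$ be the direct image of the constant sheaf of $\widetilde O_\m$. Let $p\in\Ext^*_H(\cL_\bi,\widetilde\cL)$ be integration along the fibres of $\cY_\bi\to\widetilde O_\m$. For a polynomial $f(u)$, the restriction of $p(f\kappa_{\bi,\bc})$ to $O$ is $[\Sigma]$ times the integral of $f$ over these flag varieties. The integrals give all polynomials in the Chern classes of the plus and minus parts. By \eqref{stab}, they give all of $H_K^*(\Sigma)$.

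By Lemma \ref{Par}(2), every element of $H_H^*(O,j^!\cL)$ is the restriction of some $\beta\in\Ext_H^*(\widetilde\cL,\cL)$. We have $\beta pf\in R$. By Lemma \ref{Par}(3), the elements $\beta pf\kappa_{\bi,\bc}$ span the summand of $\cQ_s(O,\cL)$ indexed by $\Sigma$.
\end{proof}

\begin{proposition}\label{GeoInj}
The natural map $\iota_*:\cQ_s(\cL)\to H_K^*(V,\cL)$ is injective.
\end{proposition}

\begin{proof}
We have $\cQ_s(\cL)=\Ext_K^*(\C_{V^s},\cL)$, and $\iota_*$ is composition with the restriction map $\C_V\to\C_{V^s}$. Composing further with the Gysin map gives multiplication by the Euler class $e\in H_K^*(\pt)$ of $V/V^s$. So $e$ kills the kernel of $\iota_*$.

Every $K_y$ contains the torus that scales $\VV^+$ and fixes $\VV^-$. This torus has only nonzero weights on $V/V^s$. So $e$ has nonzero image in each domain $H_K^*(\Sigma)$. By Lemma \ref{Par}(1) and (3), $e$ acts injectively on $\cQ_s(\cL)$.
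\end{proof}

\begin{theorem}\label{Iso}
The $\cH$-module $\cP$ is isomorphic to the completion of $\bigoplus_s\cQ_s(\cL)$.
\end{theorem}

\begin{proof}
We have
\[
H_K^*(V,\cL)=\bigoplus_\bi H_K^*(\cB_\bi)=H_K^*(\pt)\otimes_{H_H^*(\pt)}H_H^*(V,\cL).
\]
The $\cB_{\bi,\bc}$ contain all fixed points of a maximal torus of $K$. So restriction to them embeds this module in $\bigoplus_{\bi,\bc}\C[u]1_{\bi,\bc}\subset\cD$. Under this embedding $H_K^*(\pt)$ acts by multiplication by $S_n$-invariant elements of $\cD$. By (B), the embedding is therefore $R$-linear.

The class $\iota_*\kappa_{\bi,\bc}$ restricts to zero on the other components of $\cY_\bi^s$. On $\cY_{\bi,\bc}$ it restricts to the Euler class of the normal bundle in $\cY_\bi$. The normal weights are $\pm(u_k-u_l)$ for $k<l$ with $c_k\neq c_l$. The pairs with $i_l=i_k$ come from $\cB_\bi$, and those with $i_l=i_k+1$ come from the fibre of $\cY_\bi\to\cB_\bi$. Hence $\kappa_{\bi,\bc}$ maps to $\pm e_{\bi,\bc}$.

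By Propositions \ref{GeoGen} and \ref{GeoInj}, we get $\bigoplus_s\cQ_s(\cL)\simeq\sum Re_{\bi,\bc}$. Now complete and apply Theorem \ref{Model}.
\end{proof}

\section{The multiplicity formula}

\begin{theorem}\label{Main1}
For every multisegment $\m$ we have $m(L(\m))=\sum_s\dim\cM_s(\m)$.
\end{theorem}

\begin{proof}
By (A), $R$ is Morita equivalent to the $\Ext$-algebra of $\bigoplus_\n\IC(\n)$. This algebra is nonnegatively graded, and its part of degree zero is a product of copies of $\C$. So the simple $\cH$-modules are indexed by the multisegments. Let $\pi_\m$ be the irreducible representation attached to $\IC(\m)$. By \eqref{head} and Theorem \ref{Iso},
\[
m(\pi_\m)=\sum_s\dim\cM_s(\m).
\]

It remains to check that $\pi_\m=L(\m)$. The representation $\pi_\n$ is a quotient of $i_P\tau_\bi$ if and only if $\IC(\n)$ occurs in $\cL_\bi$. Write $L(\m)=\pi_{\m'}$. Let $\bi$ be the concatenation of the words $(a,a+1,\dots,b)$ over the segments $[a,b]$ of $\m$, taken in an order that defines $L(\m)$. Then $L(\m)$ is a quotient of $i_P\tau_\bi$.

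A generic point of $\cY_\bi$ is an iterated extension of the indecomposable quiver representations attached to these segments. The extension splits, because no segment precedes a later one. So $\cL_\bi$ is supported on $\overline{O_\m}$, and $O_{\m'}\subset\overline{O_\m}$. Since $\m\mapsto\m'$ is a permutation of a finite set, it is the identity.
\end{proof}

For the applications we localize $\cM_s(\m)$ on the orbit $O_\m$.

\begin{lemma}\label{Local}
The projection $\cQ_s(\IC(\m))\to\cM_s(\m)$ factors through the restriction map
\[
\cQ_s(\IC(\m))\longrightarrow\bigoplus_{\Sigma\subset O_\m}H_K^*(\Sigma)\cdot[\Sigma].
\]
The induced surjection onto $\cM_s(\m)$ kills the multiples of $H_H^{>0}(O_\m)$.
\end{lemma}

\begin{proof}
The restriction map is surjective, and its kernel is $\cQ_s(\overline{O_\m}\smallsetminus O_\m,\IC(\m))$. By Proposition \ref{GeoGen}, the kernel is spanned by images of morphisms from shifts of sheaves $\IC(\n)$ with $\n\neq\m$. Such morphisms have positive degree, so the kernel dies in $\cM_s(\m)$. The last assertion holds because $\Ext_H^{k}(\IC(\m),\IC(\m))\to H_H^{k}(O_\m)$ is surjective, by Lemma \ref{Par}(2).
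\end{proof}

\begin{corollary}\label{Cor}
Let $\m$ have $t$ segments.
\begin{enumerate}
\item We have $m(L(\m))\leq2^t$, with equality if $L(\m)$ is generic.
\item The number $m(L(\m))$ is invariant under the Zelevinsky involution.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By \eqref{stab}, the quotient of $H_K^*(\Sigma)$ by the ideal generated by $H_H^{>0}(O_\m)$ has dimension $\prod_j\binom{m_j}{m_j^+}$. The sum of these numbers over all $s$ and $\Sigma$ is $2^t$, and Lemma \ref{Local} gives the bound. If $L(\m)$ is generic, then $O_\m$ is open. All other $\IC(\n)$ vanish on it, so there are no further relations.

(2) All our complexes are conic, because $K$ contains the torus acting on $\VV_i$ by $z^i$. The Fourier--Sato transform is therefore an equivalence of equivariant derived categories, for $H$ and for $K$. It sends $\C_{V^s}$ to a shift of the constant sheaf on the annihilator of $V^s$. This annihilator is the fixed space in $V^*$ of the involution $s'$ that equals $(-1)^is$ on $\VV_i$, and $H^{s'}=K$.

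Identify $V^*$ with $V$ by transposition. The transform then permutes the sheaves $\IC(\m)$ by the Zelevinsky involution $\m\mapsto\m^\sharp$ \cite{EM}. Hence $\cM_s(\m)\simeq\cM_{s'}(\m^\sharp)$, and we sum over $s$.
\end{proof}

\section{Distinguished representations}

\subsection{Existence of periods}

For a $K$-orbit $\Sigma\subset V^s$, let $\Lambda_\Sigma$ be the part of $\Lambda_s$ above $\Sigma$. It is a vector bundle over $\Sigma$, hence irreducible. Every irreducible component of $\Lambda_s$ is the closure of some $\Lambda_\Sigma$.

\begin{theorem}\label{Main2}
The dimension of $\cM_s(\m)$ is at least the number of irreducible components of $\Lambda_s$ lying over $O_\m$. If $\m$ is rigid, then $L(\m)$ is distinguished.
\end{theorem}

\begin{proof}
Let $\mu$ be Sato's microlocalization along $V^s$, and let $c$ be the codimension of $V^s$ in $V$. We use three properties of $\mu$ from \cite[Theorem 4.3.2, Corollary 5.4.10, Proposition 10.3.19]{KS}:
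\begin{itemize}
\item $H^*(T^*_{V^s}V,\mu\cA)=H^*(V^s,\iota^!\cA)$;
\item $\mu\cA$ is supported on the intersection of $T^*_{V^s}V$ with the singular support of $\cA$;
\item $\mu\cA[c]$ is perverse if $\cA$ is perverse.
\end{itemize}
The singular support of $\IC(\n)$ lies in $\Lambda$, and $\Lambda\cap T^*_{V^s}V=\Lambda_s$. So $\mu\IC(\n)[c]$ is a perverse sheaf on $\Lambda_s$.

Suppose that $\Sigma\subset O_\m$ and that $\overline{\Lambda_\Sigma}$ is a component of $\Lambda_s$. Let $z$ be a general point of it. For every $\n$, the stalk $(\mu\IC(\n))_z$ is concentrated in the same degree $c-\dim\Lambda_\Sigma$. Forgetting equivariance and taking the stalk at $z$ gives maps
\[
\mathrm{ev}_\Sigma:\cQ_s(\IC(\n))\longrightarrow H^*\big((\mu\IC(\n))_z\big)
\]
that commute with all morphisms between shifts of the $\IC(\n)$. A morphism of positive degree acts by zero on the right hand side. Hence, for $\n=\m$, the map $\mathrm{ev}_\Sigma$ factors through $\cM_s(\m)$.

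Near $O_\m$, the sheaf $\IC(\m)$ is a shift of $\C_{O_\m}$. The submanifolds $O_\m$ and $V^s$ meet cleanly, since $T_y(O_\m^s)=(T_yO_\m)^s$. So in local coordinates they are linear subspaces. It follows that $\mu\C_{O_\m}$ restricts to a shifted local system of rank one on each $\Lambda_{\Sigma'}$ with $\Sigma'\subset O_\m$, and vanishes elsewhere near $O_\m$.

The class $[\Sigma']$ is a nonzero section of this local system over $\Lambda_{\Sigma'}$, and is zero on the other pieces. By Lemma \ref{Par}(1) it lifts to $\cQ_s(\IC(\m))$. The value of $\mathrm{ev}_\Sigma$ on a lift is nonzero exactly when $\Sigma'=\Sigma$. This proves the first assertion.

Now let $\m$ be rigid, and let $(y,\xi)$ lie in the dense orbit of the conormal bundle of $O_\m$. Then $(y,-\xi)$ lies in the same orbit, so some $g\in H$ fixes $y$ and sends $\xi$ to $-\xi$. The generalized eigenspaces $\VV(a)$ of $g$ are preserved by $y$, and $\xi$ maps $\VV(a)$ to $\VV(-a)$. Choose a function $\epsilon:\C^\times\to\{\pm1\}$ with $\epsilon(-a)=-\epsilon(a)$, and let $s$ act on $\VV(a)$ by $\epsilon(a)$. Then $(y,\xi)\in\Lambda_s$.

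The components of $\Lambda$ are the closures of the conormal bundles of the orbits, and $(y,\xi)$ lies on only one of them. So a neighbourhood of $(y,\xi)$ in $\Lambda$ lies above $O_\m$. Any component of $\Lambda_s$ through $(y,\xi)$ therefore lies over $O_\m$.
\end{proof}

\subsection{Regular multisegments}

\begin{lemma}\label{Codim}
Let $\m$ be regular, and let $[a,b]\prec[a',b']$ be an edge of $\Gamma(\m)$. Let $\m'$ be obtained by replacing these two segments with $[a,b']$ and $[a',b]$, where the latter is omitted if it is empty. Then $O_\m$ has codimension one in $\overline{O_{\m'}}$.
\end{lemma}

\begin{proof}
The two old segments have a nonsplit extension isomorphic to the sum of the two new ones. So $O_\m\subset\overline{O_{\m'}}$. The codimension in $V$ of the orbit of $y$ is the dimension of $\Ext^1(y,y)$, which is the number of linked pairs of segments. The new pair is not linked.

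Let $[c,e]$ be a third segment of $\m$. The relation $[c,e]\prec[a,b]$ is the conjunction of $c<a\leq e+1$ and $e<b$. Write $\chi$ for the truth value of a condition. The replacement lowers the number of relations of this type by
\[
\big(\chi(c<a\leq e+1)-\chi(c<a'\leq e+1)\big)\big(\chi(e<b)-\chi(e<b')\big).
\]
By regularity, this equals $1$ if $a<c<a'$ and $b<e<b'$, and $0$ otherwise. The same count holds for the relations $[a,b]\prec[c,e]$. Both counts remain valid when $[a',b]$ is empty. Since we started from an edge, no such $[c,e]$ exists. So the number of linked pairs drops by exactly one.
\end{proof}

\begin{theorem}\label{Main3}
If $\m$ is regular, then $m(L(\m))$ is at most the number of proper $2$-colourings of $\Gamma(\m)$. Equality holds if $\m$ is also rigid.
\end{theorem}

\begin{proof}
The pairs $(s,\Sigma)$ with $\Sigma\subset O_\m$ correspond to the $2$-colourings of the segments of $\m$. The segments have distinct beginnings, so their graded dimensions are linearly independent. Hence for each $s$ there is at most one $\Sigma$. Moreover $H_K^*(\Sigma)=H_H^*(O_\m)$ by \eqref{stab}. By Lemma \ref{Local}, $\cM_s(\m)$ is spanned by the image of $[\Sigma]$. We show that this image is zero if the two ends of some edge have the same colour.

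Let $\m'$ be attached to that edge as in Lemma \ref{Codim}. The set $Y=O_\m\cup O_{\m'}$ is open in $\overline{O_{\m'}}$. It is smooth, because $\overline{O_{\m'}}$ is normal \cite{ADK} and $O_\m$ is a divisor. The restriction map $\C_Y\to\C_{O_\m}$ extends, by Lemma \ref{Par}(2), to an element
\[
\beta\in\Ext_H^1(\IC(\m'),\IC(\m)).
\]

Let $Y_0$ be the connected component of the smooth variety $Y^s$ that contains $\Sigma$. The two segments have the same colour, so their nonsplit extension can be formed inside $\VV^+$ or inside $\VV^-$. Hence $Y_0\not\subset O_\m$. For $y\in\Sigma$, it follows that $T_yY_0=(T_yY)^s$ is not contained in $T_yO_\m$. So $Y_0$ meets the divisor $O_\m$ transversally in $Y$, and the intersection is $\Sigma$.

By Lemma \ref{Par}(1), the class $[Y_0]$ lifts to some $\phi\in\cQ_s(\IC(\m'))$. The restriction of $\beta\phi$ to $O_\m$ is the intersection class $\pm[\Sigma]$. As $\beta$ has positive degree, Lemma \ref{Local} shows that $[\Sigma]$ maps to zero in $\cM_s(\m)$. Theorem \ref{Main1} now gives the inequality.

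Suppose that $\m$ is rigid and that $\Gamma(\m)$ has $h$ connected components. There are at most $2^h$ proper colourings. If $\Delta\prec\Delta'$ is not an edge, then $\Delta\prec\Delta''\prec\Delta'$ for some $\Delta''$ in $\m$. So, by induction, linked segments lie in the same component of $\Gamma(\m)$. Hence a pair $(y,\xi)$ in the dense orbit is a direct sum of $h$ pairs $(y_j,\xi_j)$, one for each component.

We have $(y,\xi)\simeq(y,-\xi)$, and no segment of $\m$ is repeated. By the Krull--Schmidt theorem, $(y_j,\xi_j)\simeq(y_j,-\xi_j)$ for each $j$. The proof of Theorem \ref{Main2} gives an involution $s_j$ for each summand. The $2^h$ involutions $\bigoplus\pm s_j$ define distinct colourings, and each gives a component lying over $O_\m$. So $m(L(\m))\geq2^h$.
\end{proof}

\subsection{The conjecture of Feigon, Lapid and Offen}

\begin{theorem}\label{Main4}
Let $E/F$ be any quadratic extension of $p$-adic fields.
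\begin{enumerate}
\item For every $N\geq10$ there is a Galois invariant irreducible representation of $\GL_N(E)$ that is not distinguished by any unitary group.
\item For $w\in S_k$ put $\m_w=\sum_{j=1}^k[j,k+w(j)]$. The proportion of $w\in S_k$ for which $L(\m_w)$ is distinguished is at most $(119/120)^{\lfloor k/5\rfloor}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take $\rho$ to be the trivial character of $E^\times$, and
\[
\m=[5,6]+[2,5]+[4,4]+[3,3]+[1,2].
\]
This multisegment is regular and has total length $10$. The five pairs in
\[
[1,2]\prec[3,3]\prec[4,4]\prec[5,6],\qquad[1,2]\prec[2,5]\prec[5,6]
\]
are edges of $\Gamma(\m)$, because in each of them the beginnings or the ends are consecutive integers. They form a cycle of length five. So $\Gamma(\m)$ has no proper $2$-colouring, and $m(L(\m))=0$ by Theorem \ref{Main3}. For $N>10$, add the segment $[8,N-3]$, which has length $N-10$ and is linked to none of the others.

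(2) The multisegment $\m_w$ is regular. Its $j$-th segment precedes its $l$-th segment exactly when $j<l$ and $w(j)<w(l)$. Suppose that the values of $w$ at five consecutive positions are in the relative order $14235$. Then the five corresponding segments form a cycle in $\Gamma(\m_w)$, and $L(\m_w)$ is not distinguished. For uniformly random $w$, this happens with probability $1/120$ in each of $\lfloor k/5\rfloor$ disjoint blocks of positions, and these events are independent.
\end{proof}

\end{document}
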